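\documentclass{amsart}
\usepackage{amssymb}
\usepackage{euscript}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{conventions}[thm]{Conventions}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\scrA}{\EuScript A}
\newcommand{\scrB}{\EuScript B}
\newcommand{\scrE}{\EuScript E}
\newcommand{\cO}{\mathcal O}
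\newcommand{\iso}{\cong}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\Ext}{\mathit{Ext}}
\renewcommand{\hom}{\mathit{hom}}
\newcommand{\Pic}{\mathit{Pic}}
\newcommand{\supp}{\mathrm{supp}}

\title[DEL PEZZO SURFACES]{Noncommutative divisors and semiorthogonal decompositions of del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Take an admissible subcategory of the derived category of a complex del Pezzo surface. We show that it is generated by an exceptional collection; in particular, these surfaces have the Jordan--H\"older property. We also determine all semiorthogonal decompositions of del Pezzo surfaces of degree at most $4$ and Picard rank one, over any field of characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}
This paper classifies the semiorthogonal decompositions of del Pezzo surfaces. The tool is the spherical twist along an anticanonical curve, which resembles a structure familiar from Lefschetz fibrations: a natural transformation from the Serre functor to the identity, regarded as a noncommutative divisor \cite{seidel2}, together with its monodromy.

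\subsection{Algebraic geometry}
Let $X$ be a smooth projective variety, and $D^b(X)$ its bounded derived category of coherent sheaves. One says that $X$ has the {\em Jordan--H\"older property} if every semiorthogonal decomposition of $D^b(X)$ can be refined to one with indecomposable components, and those components are unique up to order and equivalence. This is what one would like to know in order to extract birational invariants from $D^b(X)$ (see \cite{kuznetsov-rationality}). It fails in general \cite{bbs, kuznetsov-jh}. Having a full exceptional collection does not prevent failure: the blowup of $\bP^2$ in ten general points contains a {\em phantom}, meaning a nonzero admissible subcategory with vanishing Grothendieck group \cite{krah} (see \cite{liu-shen} for phantoms in dg categories generated by only three exceptional objects).

Del Pezzo surfaces are the natural test case, because their exceptional collections are well understood, by work of Kuleshov and Orlov:

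\begin{theorem}[{\cite[Theorems 5.2, 6.11 and 7.7]{ko}}] \label{th:ko}
Let $X$ be a complex del Pezzo surface.

(i) Any vector bundle $F$ with $\Ext^1(F,F) = 0$ is a direct sum of exceptional bundles.

(ii) Any exceptional collection in $D^b(X)$ is a subcollection of a full one.

(iii) Any two full exceptional collections are related by mutations and shifts.
\end{theorem}

This leaves the question of whether there are other admissible subcategories. Pirozhkov \cite{pirozhkov} proved that there are none for $\bP^2$. For the remaining del Pezzo surfaces he excluded phantoms, and he also classified the admissible subcategories supported on a single $(-1)$-curve. To my knowledge, the general question has remained open, already for $\bP^1 \times \bP^1$. The absence of phantoms does not answer it, since a subcategory with nonzero Grothendieck group need not contain an exceptional object. Our main result is:

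\begin{theorem} \label{th:main}
Let $X$ be a complex del Pezzo surface. Every admissible subcategory of $D^b(X)$ is generated by an exceptional collection.
\end{theorem}

Together with Theorem \ref{th:ko}(iii), this gives a complete list:

\begin{corollary} \label{th:jh}
Fix a full exceptional collection on $X$. Every semiorthogonal decomposition of $D^b(X)$ is obtained by mutating that collection, and then dividing the outcome into consecutive groups. In particular, $X$ has the Jordan--H\"older property.
\end{corollary}

\subsection{Other ground fields}
The proof constructs exceptional objects in a way which is compatible with Galois actions. That has the following consequence, where $\omega$ denotes the canonical bundle.

\begin{theorem} \label{th:field}
Let $S$ be a del Pezzo surface of degree $\leq 4$ and Picard rank one, over a field of characteristic zero. In any semiorthogonal decomposition of $D^b(S)$ with two nonzero components, one component is generated by a power of $\omega$. In particular, $\cO_S^\perp$ has no nontrivial semiorthogonal decomposition.
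\end{theorem}

The last assertion was conjectured by Auel and Bernardara \cite{ab}, as part of their study of rationality of del Pezzo surfaces.

\subsection{Noncommutative geometry}
The Fukaya category $\scrA$ of a Lefschetz fibration of real dimension $2n$ carries a bimodule map
\begin{equation} \label{eq:section}
\scrA^\vee[-n] \longrightarrow \scrA,
\end{equation}
whose cone describes Floer cohomology in the fibre. In \cite{seidel2}, Seidel interprets \eqref{eq:section} as the section defining a noncommutative anticanonical divisor, and relates maps of this kind to the monodromy at infinity. On the mirror side, \eqref{eq:section} comes from an actual anticanonical divisor $D \subset X$.

The map \eqref{eq:section} can be restricted to any full subcategory, whether or not that has a basis of thimbles (an exceptional collection). As a result, every admissible $\scrA \subset D^b(X)$ has an analogue of the monodromy at infinity, which is an autoequivalence $T$ of $D^b(D)$. In that form, the statement is due to Addington \cite{addington}. Our task is to recover the thimbles from the monodromy. To do that, we project the skyscraper sheaf of a point $x \in D$ to $\scrA$. The self-extensions of the projection can be read off from the natural map $\cO_x \rightarrow T(\cO_x)$. Since $D$ is an elliptic curve, there are few possibilities, and in the relevant ones $\Ext^1$ has dimension at most one.

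The idea of studying the projection of a point by means of $T$ is Pirozhkov's \cite{pirozhkov}, and our treatment of the case where it leads to a vector bundle is modelled on his treatment of $\bP^2$. The use of a point of $D$ which is in general position with respect to $\Pic(X)$ also goes back to \cite{pirozhkov, bk}. What has to be added is an argument that works in any Picard rank, and which covers two phenomena that do not occur on $\bP^2$: conic bundles, and subcategories supported on arbitrary configurations of curves.

A small part of the argument does not need $D$ to be ample. We record its outcome, which Borisov and Kemboi \cite{bk} obtained for blowups of $\bP^2$ in very general points of a smooth cubic.

\begin{proposition} \label{th:phantom}
A smooth complex projective rational surface which has a smooth connected anticanonical curve contains no phantoms.
\end{proposition}

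\section{Homological algebra}
This section collects formal properties of projections, and introduces the monodromy. The material is known, and is included in order to fix the statements that we will use.

\subsection{Projections}
Our setting is as follows.

\begin{setup} \label{th:setup}
(i) $X$ is a smooth projective rational surface over $\bC$, and $s$ is a section of $\omega^{-1}$ whose zero scheme $i: D \hookrightarrow X$ is a smooth connected curve. By adjunction, $D$ has genus one. On a del Pezzo surface, a general section has this property, and $\dim H^0(\omega^{-1}) \geq 2$.

(ii) We are given a semiorthogonal decomposition $D^b(X) = \langle \scrB, \scrA \rangle$, so that $\Hom^*(\scrA,\scrB) = 0$. Either component is allowed to be zero. Both are admissible, and every admissible subcategory occurs as $\scrA$.
\end{setup}

\begin{conventions}
Functors are derived, except that $H|_D$ stands for the ordinary restriction of a sheaf $H$. The skyscraper sheaf at $x$ is written as $\cO_x$, both on $D$ and on $X$. Cohomology sheaves are denoted by $\mathcal H^j$. The degree of a curve in $X$ is its intersection number with $D$.
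\end{conventions}

Any object $F$ lies in a functorial exact triangle $P(F) \rightarrow F \rightarrow Q(F)$, with $P(F) \in \scrA$ and $Q(F) \in \scrB$. For a point $x \in X$, we write this as
\begin{equation} \label{eq:point}
P_x \longrightarrow \cO_x \longrightarrow Q_x.
\end{equation}
Since $X$ is rational, the class of $\cO_x$ in $K_0(X)$ is independent of $x$, and hence so is that of $P_x$. Semiorthogonality gives
\begin{equation} \label{eq:represent}
\Hom^*(A,P_x) \iso \Hom^*(A,\cO_x) \quad \text{for $A \in \scrA$.}
\end{equation}
In particular,
\begin{equation} \label{eq:self-ext}
\Hom^*(P_x,P_x) \iso \Hom^*_D(i^*P_x,\cO_x) \quad \text{for $x \in D$.}
\end{equation}
Let $\supp(\scrA)$ be the union of the supports of all objects of $\scrA$. This is closed, because it is the support of the projection of a split-generator of $D^b(X)$. By \eqref{eq:represent},
\begin{equation} \label{eq:support}
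x \in \supp(\scrA) \;\Longleftrightarrow\; P_x \neq 0 \;\Longleftrightarrow\; x \in \supp(P_x).
\end{equation}

The roles of the two components can be exchanged by taking derived duals. This produces the {\em dual decomposition} $\langle \scrA^\vee, \scrB^\vee \rangle$, for which \eqref{eq:point} becomes
\begin{equation} \label{eq:dual}
Q_x^\vee[2] \longrightarrow \cO_x \longrightarrow P_x^\vee[2].
\end{equation}

\begin{lemma} \label{th:reduce}
Suppose that $\scrE \subset \scrA$ is generated by an exceptional collection, and contains $P_x$. Write $\scrA = \langle \scrE, \scrA' \rangle$. Then $x \notin \supp(\scrA')$.
\end{lemma}

\begin{proof}
For $A \in \scrA'$, the left hand side of \eqref{eq:represent} vanishes.
\end{proof}

\subsection{Noncommutative divisors}
Multiplication by $s$ gives a natural transformation $A \otimes \omega \rightarrow A$, with cone $i_*i^*A$. By Serre duality, we get exact triangles of morphism complexes
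\begin{equation} \label{eq:divisor}
\hom(A',A)^\vee[-2] \longrightarrow \hom(A,A') \longrightarrow \hom_D(i^*A,i^*A').
\end{equation}
For $A,A' \in \scrA$, the first two terms depend only on $\scrA$, and the map between them is \eqref{eq:section} with $n = 2$. The resulting divisor in $\scrA$ is never empty:

\begin{lemma} \label{th:nonempty}
If $\supp(\scrA) \cap D = \emptyset$, then $\scrA = 0$.
\end{lemma}

\begin{proof}
For $A \in \scrA$, multiplication by $s$ is an isomorphism $A \otimes \omega \iso A$. Serre duality then shows that $\Hom^*(\scrB,\scrA) = 0$. The derived category of a connected variety has no nontrivial completely orthogonal decomposition \cite[Proposition 3.10]{huybrechts}, and $\scrA \neq D^b(X)$ by assumption.
\end{proof}

\subsection{Monodromy}
The restriction $i^*: \scrA \rightarrow D^b(D)$ has right adjoint $P\,i_*$. Taking the cone of the counit, on the level of Fourier--Mukai kernels, defines a functor $T$ and a natural transformation $u$:
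\begin{equation} \label{eq:twist}
i^*P(i_*F) \longrightarrow F \stackrel{u_F}{\longrightarrow} T(F).
\end{equation}
We call $T$ the {\em monodromy} of $\scrA$ along $D$.

\begin{proposition}[Addington] \label{th:addington}
$T$ is an autoequivalence of $D^b(D)$.
\end{proposition}

This is an instance of \cite[Proposition 2.1]{addington}: if the cotwist of a spherical functor is a shift of the Serre functor of its source, then its restriction to any admissible subcategory is again spherical. For $i^*: D^b(X) \rightarrow D^b(D)$, which is spherical, the condition on the cotwist is expressed by \eqref{eq:divisor}. See also \cite{pirozhkov} for this particular case, and \cite[Appendix A]{kp} for a generalization.

We will evaluate $T$ on skyscraper sheaves. For $x \in D$, there are exact triangles
\begin{align}
& i^*P_x \longrightarrow \cO_x \longrightarrow T(\cO_x), \label{eq:p-triangle} \\
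& i^*Q_x \longrightarrow T(\cO_x) \longrightarrow \cO_x[2]. \label{eq:q-triangle}
\end{align}
The first is \eqref{eq:twist}. The second is the octahedral axiom for $i^*P_x \rightarrow i^*i_*\cO_x \rightarrow \cO_x$, where the last map has cone $\cO_x[2]$.

\begin{lemma} \label{th:elliptic}
One of the following holds.

(i) For each $x \in D$, $T(\cO_x)$ is a shift of a nonzero vector bundle.

(ii) $T \iso t_*(\,\cdot \otimes L)[a]$, for an automorphism $t$ of $D$, a line bundle $L$, and $a \in \bZ$.
\end{lemma}

\begin{proof}
A complex on a smooth curve is the sum of its shifted cohomology sheaves. Since $T(\cO_x)$ has only scalar endomorphisms, it is a shift of a vector bundle or of some $\cO_y$. Its rank is independent of $x$. If that rank is zero, the shift is locally constant in $x$ \cite[Corollary 6.14]{huybrechts}, and (ii) follows from \cite[Corollary 5.23]{huybrechts}.
\end{proof}

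\section{Coherent sheaves}
We need two ways of passing from information about $i^*F$ to information about $F$. The first one controls isolated points, which $D$ cannot detect. The second one controls curves.

\subsection{Mukai's inequality}
For $F \in D^b(X)$, write $\epsilon(F) = \dim \Hom^1(F,F)$. The following is a standard variant of an observation from \cite{mukai} (compare \cite{ko}).

\begin{lemma} \label{th:mukai}
Let $F' \rightarrow F \rightarrow F''$ be an exact triangle, such that $\Hom^0(F',F'') = 0$ and $\Hom^0(F',F'' \otimes \omega) = 0$. Then $\epsilon(F') + \epsilon(F'') \leq \epsilon(F)$.
\end{lemma}

\begin{proof}
The triangle gives a three-step filtration of $\hom(F,F)$. In the associated spectral sequence, the only differentials that involve the middle column in total degree $1$ are
\[
\Hom^0(F',F'') \longrightarrow \Hom^1(F',F') \oplus \Hom^1(F'',F'') \longrightarrow \Hom^2(F'',F').
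\]
The outer terms vanish, by assumption and Serre duality.
\end{proof}

\begin{lemma} \label{th:no-points}
Suppose that $\epsilon(F) \leq 1$. Then each cohomology sheaf $H$ of $F$ satisfies $\epsilon(H) \leq 1$, and has no nonzero subsheaf of finite length. If $H$ is torsion-free, it is locally free.
\end{lemma}

\begin{proof}
Lemma \ref{th:mukai} applies to truncations for the standard $t$-structure, which proves the first claim. A nonzero sheaf $Z$ of finite length has $\chi(Z,Z) = 0$ and $Z \otimes \omega \iso Z$. Therefore, $\epsilon(Z) = 2\dim \Hom(Z,Z) \geq 2$. Now apply Lemma \ref{th:mukai} to $Z \rightarrow H \rightarrow H/Z$, where $Z$ is the maximal subsheaf of finite length; this shows that $Z = 0$. If $H$ is torsion-free, its double dual $H^{**}$ is locally free, and $Z = H^{**}/H$ has finite length. The group $\Ext^1$ from $Z$ to any locally free sheaf vanishes. Hence Lemma \ref{th:mukai} applies to $Z[-1] \rightarrow H \rightarrow H^{**}$, and again $Z = 0$.
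\end{proof}

\subsection{Restriction to the divisor}
Given $F \in D^b(X)$, let $M^j$ and $N^j$ be the kernel and cokernel of $s: \mathcal H^j(F) \otimes \omega \rightarrow \mathcal H^j(F)$. These are sheaves on $D$, and there are short exact sequences
\begin{equation} \label{eq:restrict}
0 \rightarrow N^j \longrightarrow \mathcal H^j(i^*F) \longrightarrow M^{j+1} \rightarrow 0.
\end{equation}
By Nakayama's Lemma, $\supp(N^j) = \supp(\mathcal H^j(F)) \cap D$, and $\supp(i^*F) = \supp(F) \cap D$. Let $\Gamma \subset \Pic(D)$ be the image of $\Pic(X)$. Since determinants commute with derived pullback,
\begin{equation} \label{eq:det}
\det(N^j) \otimes \det(M^j)^{-1} \in \Gamma.
\end{equation}

\begin{definition}
A point $x \in D$ is {\em very general} if $\cO_D(nx) \notin \Gamma$ for all $n>0$.
\end{definition}

Since $\Gamma$ is countable, this excludes only countably many points.

\begin{lemma} \label{th:pure}
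Let $X$ be a del Pezzo surface. Suppose that $\epsilon(F) \leq 1$, and that $i^*F$ has finite support. Then each $\mathcal H^j(F)$ is either zero or pure of dimension one. Moreover, $M^j = 0$ and $\mathcal H^j(F)|_D \iso \mathcal H^j(i^*F)$. In particular, $\mathcal H^j(F)$ vanishes whenever $\mathcal H^j(i^*F)$ does.
\end{lemma}

\begin{proof}
The support of $F$ meets $D$ in a finite set. It therefore has dimension at most one, and the $M^j$ have finite length. Lemma \ref{th:no-points} gives purity and $M^j = 0$. Now use \eqref{eq:restrict}, and the fact that every curve meets the ample divisor $D$.
\end{proof}

\section{The projection of a point}
We go through the possibilities for the monodromy, and determine $P_x$ in each case. From Section (4b) onwards, $X$ is assumed to be a del Pezzo surface.

\subsection{Monodromy which fixes points}
The simplest case is that of Lemma \ref{th:elliptic}(ii) with $t = \mathit{id}$.

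\begin{lemma} \label{th:identity}
In that case, and for very general $x \in D$, either $P_x = 0$ or $Q_x = 0$.
\end{lemma}

\begin{proof}
Suppose that $P_x \neq 0$. By \eqref{eq:support} and \eqref{eq:p-triangle}, $\supp(P_x) \cap D = \{x\}$. No curve in $X$ meets $D$ only at $x$, because $x$ is very general. Hence $x$ is an isolated point of the support, and $P_x$ has a direct summand $A$ with support $\{x\}$. The complex $A^\vee \otimes Q_x$ has finite support, and its hypercohomology $\Hom^*(A,Q_x)$ vanishes. It must then be zero, which means that $x \notin \supp(Q_x)$. Therefore, $\Hom^*(Q_x,Q_x) \iso \Hom^*(\cO_x,Q_x) = 0$.
\end{proof}

\subsection{Vector bundles}
Next, take the situation of Lemma \ref{th:elliptic}(i). Fix a very general $x \in D$, and write $T(\cO_x) = V[a]$, with $V$ a vector bundle.

\begin{lemma} \label{th:shift}
The shift $a$ is either $1$ or $2$.
\end{lemma}

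\begin{proof}
Suppose that $a \neq 1$. By \eqref{eq:p-triangle}, and because $\Hom(\cO_x,V) = 0$, the nonzero cohomology sheaves of $i^*P_x$ are $\cO_x$ in degree $0$, and $V$ in degree $1-a$. For $F = P_x$ and $j = 0$, \eqref{eq:restrict} leaves two options.

The first is that $M^1 \iso \cO_x$. Then, the subsheaf $Z \subset \mathcal H^1(P_x)$ of sections killed by a power of $s$ is nonzero and has finite length. Multiplication by $s$ is injective on the quotient by $Z$, so $Z|_D$ is a nonzero torsion subsheaf of $N^1 \subset \mathcal H^1(i^*P_x)$. That is impossible, since the latter sheaf is either zero or $V$.

The second is that $N^0 \iso \cO_x$. Since $\cO_D(x) \notin \Gamma$, \eqref{eq:det} implies that $M^0 \neq 0$. By \eqref{eq:restrict}, $\mathcal H^{-1}(i^*P_x) \neq 0$, which means that $a = 2$.
\end{proof}

If $a = 1$, \eqref{eq:p-triangle} says that $i^*P_x$ is a sheaf, and fits into an exact sequence
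\begin{equation} \label{eq:extension}
0 \rightarrow V \longrightarrow i^*P_x \longrightarrow \cO_x \rightarrow 0.
\end{equation}
If $a = 2$, we dualize \eqref{eq:q-triangle}, bearing in mind that $\cO_x^\vee \iso \cO_x[-1]$ on $D$. The outcome is that $i^*(Q_x^\vee[2])$ is an extension of $\cO_x$ by $V^\vee$. In view of \eqref{eq:dual}, we can therefore always achieve \eqref{eq:extension}, for some vector bundle $V$, by passing to the dual decomposition if necessary.

\begin{lemma} \label{th:bundle}
If \eqref{eq:extension} holds for a very general $x$, then $P_x$ is a vector bundle, and $\Hom^j(P_x,P_x) = 0$ for $j \neq 0$.
\end{lemma}

\begin{proof}
We have $\Ext^1_D(V,\cO_x) = 0$ and $\Ext^1_D(\cO_x,\cO_x) = \bC$. By \eqref{eq:self-ext}, $\epsilon(P_x) \leq 1$, so Lemma \ref{th:no-points} applies. For $j \neq 0$, \eqref{eq:restrict} gives $N^j = 0$. The support of $\mathcal H^j(P_x)$ is then disjoint from $D$, hence finite, and so that sheaf vanishes. We also get $M^0 = 0$. In other words, $P_x$ is a sheaf on which multiplication by $s$ is injective.

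Let $H \subset P_x$ be its torsion subsheaf. Multiplication by $s$ is injective on both $H$ and $P_x/H$. Hence $H|_D$ is a torsion subsheaf of $i^*P_x$, whose determinant lies in $\Gamma$. By \eqref{eq:extension}, it is either zero or $\cO_x$, and the second option is excluded by the choice of $x$. As before, it follows that $H = 0$. Lemma \ref{th:no-points} now shows that $P_x$ is locally free, and the last claim follows from \eqref{eq:self-ext}.
\end{proof}

\begin{lemma} \label{th:summands}
In the same situation, the indecomposable summands of $P_x$ are exceptional bundles, whose restrictions to $D$ are stable. If one takes one summand from each isomorphism class, they can be ordered so as to form an exceptional collection.
\end{lemma}

\begin{proof}
The summands are exceptional by Theorem \ref{th:ko}(i). For any two of them, $E$ and $E'$, the higher $\Ext$ groups vanish in both directions. From \eqref{eq:divisor}, one gets
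\[
\Hom(E,E') \iso \Hom_D(E|_D,E'|_D).
\]
Hence the restrictions are simple, which on an elliptic curve means stable; and non-isomorphic summands have non-isomorphic restrictions. A nonzero map between non-isomorphic stable bundles strictly increases the slope. It therefore suffices to order the summands by the slopes of their restrictions.
\end{proof}

\subsection{Conic bundles}
The remaining case is that of Lemma \ref{th:elliptic}(ii) with $t \neq \mathit{id}$. Write $C = c_1(P_x)$, which is independent of $x$.

\begin{lemma} \label{th:conic}
In that case, $a = 1$, $C^2 = 0$ and $C \cdot D = 2$. For any $x \in D$ such that $t(x) \neq x$, the object $P_x$ is a simple sheaf of pure dimension one.
\end{lemma}

\begin{proof}
If $t(x) \neq x$, \eqref{eq:p-triangle} gives $i^*P_x \iso \cO_x \oplus \cO_{t(x)}[a-1]$. By \eqref{eq:self-ext},
\[
\Hom^*(P_x,P_x) \iso \bC \oplus \bC[-1],
\]
so Lemma \ref{th:pure} applies. Take $x$ to be very general as well. By \eqref{eq:det}, $\mathcal H^0(i^*P_x)$ cannot be $\cO_x$, which forces $a = 1$. Returning to an arbitrary $x$ with $t(x) \neq x$, we see that $P_x$ is a simple pure sheaf, with $P_x|_D$ of length $2$. Finally, $C^2 = -\chi(P_x,P_x) = 0$ by Riemann--Roch.
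\end{proof}

An effective class with these intersection numbers defines a conic bundle
\begin{equation} \label{eq:conic-bundle}
\pi: X \longrightarrow \bP^1.
\end{equation}
We recall the reason. By adjunction and the Hodge index theorem, a curve of degree one is either a $(-1)$-curve or, if $D^2 = 1$, a member of $|D|$. Riemann--Roch gives $\dim |C| \geq 1$. If $|C|$ had a fixed component, $C$ would be the sum of $D$ and a curve of degree one, contradicting $C^2 = 0$. Hence $|C|$ has no base points. Each of its members is either a smooth rational curve, or a pair of $(-1)$-curves meeting transversally in one point; and these are the fibres of \eqref{eq:conic-bundle}.

\begin{lemma} \label{th:line-bundle}
There is a line bundle $M$ on $X$, such that the exceptional pair $(M,M(C))$ lies in $\scrA$, and the subcategory which it generates contains $P_x$ for some $x \in X$.
\end{lemma}

\begin{proof}
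Here, we let the anticanonical curve vary. Fix a fibre $C_b = \pi^{-1}(b)$, and choose a smooth $D' \in |D|$ which meets it in two distinct points. A general $D'$ will do, by Bertini's theorem (if $D^2 = 1$, the pencil $|D|$ has a base point; but that point lies on no $(-1)$-curve, and the members of the pencil have distinct tangents there).

Let $T'$ be the monodromy of $\scrA$ along $D'$. By \eqref{eq:p-triangle}, $T'(\cO_z)$ has rank zero and determinant $\cO_{D'}(z) \otimes \cO(-C)|_{D'}$. Hence $T'$ is as in Lemma \ref{th:elliptic}(ii), and its automorphism $t'$ satisfies $z + t'(z) \sim C|_{D'}$. This says that $t'$ is the covering involution of $\pi|D'$. A point $x_b \in C_b \cap D'$ is not fixed by $t'$, so Lemma \ref{th:conic} shows that $P_{x_b}$ is a simple pure sheaf. Its support cycle is a member of $|C|$ which contains $x_b$, hence equals $C_b$. A pure sheaf with that support cycle is either a line bundle on $C_b$, or a direct sum of line bundles on two components, and simplicity excludes the second option. So $P_{x_b}$ is a line bundle on $C_b$. Its total degree is determined by its class in $K_0(X)$, and is therefore independent of $b$.

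Since $\pi$ has a section, there is a line bundle $M$ with that degree on the fibres. Twisting by a component of a singular fibre changes the bidegree on that fibre by $(-1,1)$, and does not affect the other fibres. We can therefore arrange that
\[
M \otimes \pi^*\cO_b \iso P_{x_b} \in \scrA \quad \text{for all $b \in \bP^1$.}
\]
For $B \in \scrB$, it follows that $\Hom^*(\cO_b, \pi_*(M^{-1} \otimes B)) = 0$ for all $b$, whence $\pi_*(M^{-1} \otimes B) = 0$. This shows that $M \otimes \pi^*D^b(\bP^1)$ is contained in ${}^\perp\scrB = \scrA$. That category is generated by $(M,M(C))$, and contains each $P_{x_b}$.
\end{proof}

Lemmas \ref{th:identity}--\ref{th:line-bundle} combine into the following statement.

\begin{proposition} \label{th:three-cases}
Let $X$ be a del Pezzo surface. After possibly passing to the dual decomposition, there is a point $x \in X$ for which one of the following holds.

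(i) $P_x = 0$.

(ii) $P_x$ is a nonzero vector bundle, with the properties from Lemmas \ref{th:bundle} and \ref{th:summands}.

(iii) $C = c_1(P_x)$ is the class of a fibre of a conic bundle, and $P_x \in \langle M,M(C) \rangle \subset \scrA$ for some line bundle $M$.

In each case, $P_x$ lies in a subcategory of $\scrA$ generated by a (possibly empty) exceptional collection. \qed
\end{proposition}

\begin{example}
Take $X = \bP^1 \times \bP^1$. For $\scrA = \langle \cO, \cO(1,0) \rangle$, the object $P_x$ is the structure sheaf of a ruling through $x$, which is case (iii). For $\scrA = \langle \cO, \cO(1,1) \rangle$, one has $Q_x = (\cO(-1,0) \oplus \cO(0,-1))[2]$, and the dual decomposition falls under case (ii).
\end{example}

\section{Exceptional collections}
By Proposition \ref{th:three-cases} and Lemma \ref{th:reduce}, what remains to be understood are subcategories whose support is not all of $X$. We deal with those first, and then prove the results stated in the introduction.

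\subsection{Subcategories supported on curves}
We use the same method, but now at a special point of $D$.

\begin{proposition} \label{th:curves}
Let $X$ be a del Pezzo surface. If $\supp(\scrA) \neq X$, then $\scrA$ is generated by an exceptional collection of the form $\cO_{e_1}(k_1),\dots,\cO_{e_m}(k_m)$, where the $e_j$ are pairwise disjoint $(-1)$-curves.
\end{proposition}

\begin{proof}
Suppose that $\scrA \neq 0$. Choose $D$ so that it is not contained in $\supp(\scrA)$. For all but finitely many $y \in D$ we have $P_y = 0$, hence $T(\cO_y) \iso \cO_y$. By Lemma \ref{th:elliptic}, the same then holds for every $y \in D$.

By Lemma \ref{th:nonempty}, there is a point $x \in \supp(\scrA) \cap D$. From \eqref{eq:support} we know that $i^*P_x \neq 0$. The map $\cO_x \rightarrow T(\cO_x) \iso \cO_x$ is therefore zero, and
\[
i^*P_x \iso \cO_x \oplus \cO_x[-1].
\]
By \eqref{eq:self-ext}, both $\Hom^1(P_x,P_x)$ and $\Hom^{-1}(P_x,P_x)$ are one-dimensional. Lemma \ref{th:pure} shows that $P_x$ has exactly two nonzero cohomology sheaves $H^0$ and $H^1$, in degrees $0$ and $1$. Each of them is a torsion-free sheaf of rank one on an integral curve of degree one. If $H$ is one of these sheaves and $e$ its support, then
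\[
e^2 = -\chi(H,H) \leq \epsilon(H) - 1 \leq 0
\]
by Lemma \ref{th:no-points}. Hence $e$ is a $(-1)$-curve, and $H$ is a line bundle on it. Furthermore,
\[
\Hom(H^1,H^0) \iso \Hom^{-1}(P_x,P_x) \iso \bC.
\]
This forces the two curves, and the degrees of the two line bundles, to agree: $H^0 \iso H^1 \iso \cO_e(k)$. That sheaf is exceptional, so $\Ext^2(H^1,H^0) = 0$, and $P_x \iso H^0 \oplus H^1[-1]$. In particular, $\cO_e(k) \in \scrA$.

Write $\scrA = \langle \cO_e(k), \scrA' \rangle$, and repeat the argument with $\scrA'$. The rank of the Grothendieck group drops by one at each step, so the process terminates, and it can only do so with the zero category. For two distinct members of the resulting exceptional collection, semiorthogonality gives $e \cdot e' = -\chi(\cO_e(k),\cO_{e'}(k')) = 0$, so the curves are disjoint.
\end{proof}

\subsection{The classification}
All the ingredients are now in place.

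\begin{proof}[Proof of Theorem \ref{th:main}]
It suffices to show that both components of any decomposition $\langle \scrB,\scrA \rangle$ are generated by exceptional collections. That statement is unaffected by passing to the dual decomposition. By Proposition \ref{th:three-cases} and Lemma \ref{th:reduce}, we may therefore assume that $\scrA = \langle \scrE, \scrA' \rangle$, where $\scrE$ is generated by an exceptional collection, and $\supp(\scrA') \neq X$. By Proposition \ref{th:curves}, $\scrA$ is generated by an exceptional collection. Extend that to a full collection, using Theorem \ref{th:ko}(ii). Left mutations move the additional objects past the original ones, without changing the latter. The mutated objects form an exceptional collection which generates $\scrA^\perp = \scrB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:field}]
The surface and the decomposition are defined over a finitely generated subfield, over which the Picard rank is still one. We may therefore assume that the ground field $\bK$ is contained in $\bC$. Let $X = S \times_{\bK} \bC$, and write $d \leq 4$ for its degree. The group $G = \mathit{Aut}(\bC/\bK)$ acts on the scheme $X$. It acts on $\Pic(X)$ through a finite quotient, and all invariant classes are rational multiples of the canonical class $K$. By base change \cite{kuznetsov-base}, we get a $G$-invariant decomposition $D^b(X) = \langle \scrB, \scrA \rangle$ with nonzero components. An object on $S$ belongs to one of the original components if and only if its pullback belongs to the corresponding one on $X$. Hence, it is enough to show that $\scrA$ or $\scrB$ is generated by a power of $\omega$.

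A $G$-invariant admissible subcategory whose support is not all of $X$ must be zero. Otherwise, by Proposition \ref{th:curves}, its support would be an invariant divisor with negative self-intersection. This excludes case (i) of Proposition \ref{th:three-cases}. Case (iii) is excluded because $C$ would be a nonzero invariant class with $C^2 = 0$. After dualizing if necessary, we are therefore in case (ii).

Let $E$ be an indecomposable summand of $P_x$. We claim that it is a power of $\omega$. After tensoring the decomposition with such a power, we may assume that the slope $\mu$ of $E|_D$ satisfies
\begin{equation} \label{eq:window}
-d < \mu \leq 0.
\end{equation}
Any conjugate $g^*E$ is a summand of a vector bundle $g^*P_x = P_y$. For two such bundles, $\Hom^*(P_y,P_{y'}) \iso \Hom^*(P_y,\cO_{y'})$ is concentrated in degree zero. Let $F$ be a sum of conjugates of $E$, one for each element in the orbit of $c_1(E)$. It follows that $\chi(F,F) > 0$. Write $r$ for the rank of $F$, and $c_1(F) = qK$ with $q \in \bQ$. Riemann--Roch gives
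\begin{equation} \label{eq:rr}
\chi(F,F) = 2r\,\chi(F) - (r^2 - d\,rq + d\,q^2).
\end{equation}
The quadratic form in brackets is nonnegative, because $d \leq 4$. Hence $\chi(F) > 0$. All conjugates have the same Euler characteristic, so $\chi(E) > 0$.

Therefore, one of $E$ and $E^\vee \otimes \omega$ has a nonzero section. Divide that section by the highest possible power $s^n$, and restrict to $D$. This gives a nonzero section of a stable bundle of slope $\mu - nd$ or $-\mu - (n+1)d$, respectively. A stable bundle of nonpositive slope with a nonzero section is trivial. By \eqref{eq:window}, we must be in the first case, with $n = 0$ and $E|_D \iso \cO_D$. Then $E$ is a line bundle with a section whose zero set is disjoint from $D$, which means that $E \iso \cO$. This proves the claim.

Only one power $\omega^j$ can occur in $P_x$, because $\Ext^2(\omega^j,\omega^{j'}) \neq 0$ for $j<j'$. Write $\scrA = \langle \omega^j, \scrA' \rangle$. The subcategory $\scrA'$ is $G$-invariant, and its support omits $x$ by Lemma \ref{th:reduce}. Hence $\scrA' = 0$, as required.

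Finally, suppose that $\cO_S^\perp = \langle \scrB_1,\scrB_2 \rangle$, with both components nonzero. Apply what we have proved to the decomposition of $D^b(S)$ into $\scrB_1$ and $\langle \scrB_2, \cO_S \rangle$. The second piece is decomposable, so it is $\scrB_1$ which must be generated by some $\omega^j$. But $\chi(\omega^j) = 1 + d\,j(j-1)/2 \neq 0$, contradicting $\omega^j \in \cO_S^\perp$.
\end{proof}

\subsection{Other anticanonical surfaces}
For the last proof, we return to the generality of Setup \ref{th:setup}.

\begin{proof}[Proof of Proposition \ref{th:phantom}]
Suppose that $K_0(\scrA) = 0$. By \eqref{eq:twist}, $T$ acts as the identity on $K_0(D)$. It is therefore of the form from Lemma \ref{th:elliptic}(ii), with $t = \mathit{id}$ and $L \iso \cO_D$. Take a very general $x \in D$. Since $[Q_x] = [\cO_x] \neq 0$ in $K_0(X)$, Lemma \ref{th:identity} says that $P_x = 0$. Hence $u_{\cO_x}$ is an isomorphism, which implies that $a = 0$.

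For $y \in D$, let $q_y: \cO_D \rightarrow \cO_y$ be the evaluation map. Naturality of $u$ says that
\[
u_{\cO_y} \circ q_y = T(q_y) \circ u_{\cO_D}.
\]
Setting $y = x$ shows that $u_{\cO_D}$ is nonzero, and thus an isomorphism. Then, the same equation shows that $u_{\cO_y}$ is an isomorphism for every $y$. By \eqref{eq:p-triangle} and \eqref{eq:support}, $\supp(\scrA)$ is disjoint from $D$, and Lemma \ref{th:nonempty} gives $\scrA = 0$.
\end{proof}

\begin{remark}
We have not proved the analogue of Theorem \ref{th:main} for all surfaces as in Proposition \ref{th:phantom}. There are two obstacles. If $X$ contains $(-2)$-curves, $P_x$ can have cohomology sheaves supported on them, which neither $D$ nor Lemma \ref{th:no-points} detects. In addition, one would need a replacement for Theorem \ref{th:ko}. For rational surfaces without an anticanonical curve, the analogue of Theorem \ref{th:main} is false in general, by \cite{krah}.
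\end{remark}

\end{document}
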